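\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lie}{\mathbb{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}
\newcommand{\blank}{{\square}}
\newcommand{\pspace}{\mathbf{PSPACE}}
\newcommand{\expspace}{\mathbf{EXPSPACE}}
\newcommand{\espace}{\mathbf{ESPACE}}
\newcommand{\ceql}{\mathbf{C_{=}L}}
\newcommand{\dtime}{\mathbf{DTIME}}
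\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\out}{out}

\title{The Computational Complexity of Rational Homotopy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homotopy groups are among the most basic invariants of a space, and among the hardest to calculate. For a simply connected finite simplicial complex $X$, the group $\pi_k(X)$ is computable in polynomial time when $k$ is fixed. When $k$ is part of the input, Anick proved in 1989 that even its rank is $\#\mathbf{P}$-hard to compute. How hard is this problem exactly?

We show that it is complete for polynomial space. Already deciding whether $\pi_k(X)$ is infinite is $\pspace$-complete for $k$ in unary, and $\expspace$-complete for $k$ in binary, on complexes of dimension six. Comparing the rank with a threshold is $\pspace$-complete in dimension four. We also characterize what happens when one part of the input is fixed. The rank is computable in polynomial time with an exponent independent of $k$ if and only if $\ceql$ lies in a fixed polynomial time. It is computable in time polynomial in $k$ for every fixed $X$ if and only if $\mathbf{E}=\espace$. The lower bounds realize the factored configuration graphs of Gupta, Huang, Impagliazzo, Woo and Ye inside the homotopy groups of a small complex.
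\end{abstract}

\tableofcontents

\section{Introduction}

A triangulated space is a finite object, so one can ask how much computation its invariants require. Homology needs only linear algebra on matrices about as large as the input. Homotopy groups behave differently. The group $\pi_k(X)$ classifies maps from the $k$-sphere to $X$ up to deformation, and a complex with a handful of cells can have homotopy groups whose rank grows exponentially with $k$.

Triviality of the fundamental group is undecidable, so algorithms are usually given a simply connected input. Brown \cite{Bro57} showed that all homotopy groups are then computable. \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW14a} gave a polynomial-time algorithm for each fixed $k$. In the other direction, Anick \cite{Ani89} proved that computing the rank of $\pi_k(X)$ is $\#\mathbf{P}$-hard when $k$ is given in unary, and Matou\v{s}ek \cite{Mat13} proved $\mathbf{W}[1]$-hardness with parameter $k$. To our knowledge these are the strongest lower bounds known, and no matching upper bound has accompanied either. This leaves a basic question: what is the exact complexity of the rank of a homotopy group?

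We answer it using an idea from the study of succinct graphs. Gupta, Huang, Impagliazzo, Woo and Ye \cite{GHIWY25} consider \emph{factored graphs}, which are built from small graphs by products and unions. They cut the tape of a Turing machine into segments and observe that one step affects at most two neighboring segments. The configuration graph is therefore a union of tensor products in which almost every factor is an identity. Our inputs are not compressed at all. However, iterated Whitehead products form tensor powers inside a space, and we show that a small explicit complex can carry such a factored object in its higher homotopy groups.

\subsection{Definition of the Problems}

An input is a finite simplicial complex $X$, given by the list of all its simplices, and an integer $k\ge2$. We write $N$ for the length of the description of $X$. As in earlier work, $X$ is promised to be simply connected. The group $\pi_k(X)$ is then finitely generated and abelian. Its \emph{rank} $\rk\pi_k(X)$ is the dimension of the \emph{rational homotopy group} $\pi_k(X)\otimes\Q$. We consider two decision problems.
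\begin{enumerate}
\item \textbf{Infiniteness.} Given $X$ and $k$, is $\pi_k(X)$ infinite?
\item \textbf{Rank.} Given $X$, $k$ and a binary integer $r$, is $\rk\pi_k(X)>r$?
\end{enumerate}
The first is the case $r=0$ of the second. Lower bounds for either apply to any algorithm that computes the group $\pi_k(X)$ itself. Completeness always refers to polynomial-time many-one reductions whose outputs satisfy the promise.

\subsection{Our Contributions}

Our first result determines the complexity in Anick's setting.

\begin{theorem}[$\pspace$-completeness]\label{thm:pspace}
Let $k$ be given in unary. Then $\rk\pi_k(X)$ is computable in polynomial space. Infiniteness is $\pspace$-complete, even for $2$-connected complexes of dimension $6$. Rank is $\pspace$-complete, even for simply connected complexes of dimension $4$.
\end{theorem}

This raises Anick's lower bound from $\#\mathbf{P}$ to $\pspace$ in the same dimension, and shows that the hardness is present in a single bit of the answer. Both dimensions are the smallest possible for the stated connectivity, unless $\mathbf{P}=\pspace$ (Proposition~\ref{prop:low}). Writing $k$ in binary gives an unconditional lower bound.

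\begin{theorem}[$\expspace$-completeness]\label{thm:expspace}
Let $k$ be given in binary. Then Infiniteness is $\expspace$-complete, even for $2$-connected complexes of dimension $6$. In particular, it cannot be solved in polynomial space.
\end{theorem}

Next we fix $k$. The exponent in the algorithm of \cite{CKMVW14a} depends on $k$. For the rank, we show that removing this dependence is equivalent to a collapse of complexity classes. Here $\ceql$ is the exact counting analogue of $\mathbf{NL}$, for which singularity of integer matrices is complete.

\begin{theorem}[Fixed degree]\label{thm:degree}
The following are equivalent.
\begin{enumerate}
\item For some constant $C$ and every fixed $k$, $\rk\pi_k(X)$ is computable in time $O(N^C)$.
\item For some constant $C$ and every fixed $k$, Infiniteness is decidable in time $O(N^C)$ on $2$-connected complexes of dimension $6$.
\item For some constant $C$, $\ceql\subseteq\dtime(n^C)$.
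\end{enumerate}
\end{theorem}

Since $\mathbf{NL}\subseteq\ceql$, a fixed-parameter algorithm would put all of $\mathbf{NL}$ in one polynomial time bound. This includes $k$-Clique for every $k$, which is the consequence that follows from \cite{Mat13}. The statement is modeled on the equivalence proved for reachability in \cite[Theorem 1.3]{GHIWY25}.

Finally, we fix the space and let only $k$ vary.

\begin{theorem}[Fixed complex]\label{thm:complex}
The following are equivalent.
\begin{enumerate}
\item For every simply connected finite complex $X$, the function $k\mapsto\rk\pi_k(X)$ is computable in time polynomial in $k$.
\item The same holds for every such $X$ of dimension $4$.
\item $\mathbf{E}=\espace$.
\end{enumerate}
\end{theorem}

\subsection{Technical Overview}

\paragraph*{A factored matrix}
Write a configuration of a machine as a string $uqv$, with the state $q$ placed between two tape cells. One step rewrites $q$ together with one adjacent letter. We turn each such rule into a linear relation and apply it in every context. On a tape of $s$ cells this gives a matrix $\Phi_s$ whose blocks have the form
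\[
I\otimes\dots\otimes I\otimes\Phi_1\otimes I\otimes\dots\otimes I .
\]
This is the linear-algebraic form of the factored configuration graph in \cite[Section 5]{GHIWY25}.

\paragraph*{Controlling the kernel}
We want $\Phi_s$ to have a kernel exactly when the machine accepts. The obstacle is that the relations also apply to meaningless configurations, whose cycles could create unwanted dependencies. We give a configuration weight $3$ and its successors total weight at most $2$, which makes the transition relations independent on every tape. One further relation sets all starting configurations to zero. A dependency then arises only when a properly started computation has already been reduced to zero by the transitions.

\paragraph*{From the matrix to a space}
We take one sphere for each state and two for each letter, a left copy and a right copy. We attach cells that make the left spheres commute with the right spheres. An iterated Whitehead product of a state with letters then records two independent stacks, that is, a configuration. One more cell imposes each relation. The rational homotopy of the resulting complex is generated by the letters and by the kernels and cokernels of all the matrices $\Phi_s$. With $3$-spheres, only the kernels can produce infinite groups in even degree.

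\paragraph*{The upper bound}
The bar construction expresses the homology of the loop space through exponentially large matrices of the same factored shape. Their ranks can be found in polynomial space, and they determine the ranks of the homotopy groups. This direction combines standard tools.

\subsection{Related Work}

Complexes with cells attached along sums of Whitehead products are the classical source of complicated rational homotopy. Anick used them to construct an irrational loop space Poincar\'e series \cite{Ani82}, to prove undecidability results about such series \cite{Ani85}, and to prove $\#\mathbf{P}$-hardness \cite{Ani89}. The last result was transferred to simplicial inputs in \cite{CKMVW14b}. We use the same class of spaces. Working over a product of two free Lie algebras goes back to the examples of L\"ofwall and Roos \cite{LR80}.

Representing space-bounded computation by a linear system is the basis of the theory of $\ceql$; see \cite{ABO99}. The passage between unary inputs and exponential classes in Theorem~\ref{thm:complex} follows Book \cite{Boo74}. Strong hardness results are also known for the homology of implicitly described complexes, such as clique complexes \cite{CK24}. There the complex itself can be exponentially large, while ours is explicit and has constant dimension.

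\subsection{Outline}

Section~\ref{sec:prelim} collects the algebraic and topological facts we use. Section~\ref{sec:lower} proves the lower bounds in Theorems~\ref{thm:pspace} and~\ref{thm:expspace}, and Section~\ref{sec:upper} proves the matching upper bounds. Section~\ref{sec:fixed} treats fixed degree, fixed complexes and low dimension.

\section{Preliminaries}\label{sec:prelim}

All vector spaces are over $\Q$ and have finite dimension in each degree. For a graded space $V$, let $V(z)=\sum_i(\dim V_i)z^i$. A \emph{quasi-isomorphism} is a chain map that induces an isomorphism on homology. Our general reference is \cite{FHT01}.

\subsection{Graded Lie Algebras}

Lie algebras are graded in positive degrees and follow the Koszul sign rule. We write $\Lie(V)$ for the free graded Lie algebra on $V$, and $U\fg$ for the universal enveloping algebra of $\fg$. Then $U\Lie(V)$ is the tensor algebra $T(V)$.

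\begin{fact}[Poincar\'e--Birkhoff--Witt; {\cite[\S21]{FHT01}}]\label{fact:pbw}
If $\rho_i=\dim\fg_i$, then
\[
U\fg(z)=\prod_{i\text{ odd}}(1+z^i)^{\rho_i}\prod_{i\text{ even}}(1-z^i)^{-\rho_i}.
\]
For $\fg=\Lie(V)$, this series equals $1/(1-V(z))$.
\end{fact}

The coefficient of $z^i$ is $\rho_i$ plus a quantity determined by $\rho_1,\dots,\rho_{i-1}$. Thus the dimensions of $\fg$ and of $U\fg$ up to degree $k$ can be computed from one another by truncated power series arithmetic, in time polynomial in $k$ and their bit length. The same holds for $V$ and $\Lie(V)$.

\begin{fact}[{\cite[Appendix B]{Qui69}}]\label{fact:quillen}
For a positively graded chain complex $C$, we have $H(\Lie(C))\cong\Lie(H(C))$. For a differential graded Lie algebra $\fg$, the natural map $UH(\fg)\to H(U\fg)$ is an isomorphism.
\end{fact}

The next lemma is the graded form of Lazard's elimination theorem.

\begin{lemma}\label{lem:lazard}
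The kernel $\fk$ of the projection $\Lie(A\oplus Z)\to\Lie(A)$ is the free graded Lie algebra on $T(A)\otimes Z$, where $x_1\cdots x_m\otimes y$ stands for $[x_1,[\dots,[x_m,y]]]$.
\end{lemma}

\begin{proof}
The subalgebra generated by these brackets contains $Z$ and is closed under bracketing with $A$ and $Z$. Hence it equals $\fk$, and $\Lie(T(A)\otimes Z)$ maps onto $\fk$. By Fact~\ref{fact:pbw}, the enveloping algebras of both have the series $(1-A(z))/(1-A(z)-Z(z))$. So their dimensions agree in every degree.
\end{proof}

\subsection{Rational Homotopy}

Let $\fg(X)$ be the graded Lie algebra with $\fg(X)_i=\pi_{i+1}(X)\otimes\Q$. Its bracket is the Whitehead product, up to sign.

\begin{fact}[Cellular Lie models; {\cite[\S24]{FHT01}}]\label{fact:model}
Let $d\ge2$. Let $X$ be obtained from a finite wedge of $d$-spheres by attaching finitely many $2d$-cells along integer combinations of Whitehead products of these spheres. Form the free graded Lie algebra with a cycle of degree $d-1$ for each sphere, and a generator of degree $2d-1$ for each cell whose differential is the corresponding combination of brackets. Its homology is isomorphic to $\fg(X)$.
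\end{fact}

\begin{fact}[\cite{MM65}]\label{fact:mm}
If $X$ is simply connected, the homology of its loop space satisfies $H_*(\Omega X;\Q)\cong U\fg(X)$.
\end{fact}

Order the vertices of $X$, and let $C^*(X)$ be its algebra of rational simplicial cochains, with coboundary $\delta$ and the cup product.

\begin{fact}[Bar construction; \cite{Ada56,EM66}]\label{fact:bar}
Let $X$ be a simply connected finite complex. Let $\cA\subseteq C^*(X)$ be a differential graded subalgebra with $\cA^0=\Q\cdot1$ and $\cA^1=0$, whose inclusion is a quasi-isomorphism. Consider the complex spanned by tensors $[a_1|\cdots|a_m]$ with $a_i\in\cA^{\ge2}$, placed in degree $\sum_i(\deg a_i-1)$, with differential
\[
D[a_1|\cdots|a_m]=\sum_i\pm[a_1|\cdots|\delta a_i|\cdots|a_m]+\sum_i\pm[a_1|\cdots|a_ia_{i+1}|\cdots|a_m],
\]
where the signs are the usual Koszul signs. Its cohomology is $H^*(\Omega X;\Q)$.
\end{fact}

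\subsection{Complexity Classes}

We write $\mathbf{E}=\dtime(2^{O(n)})$ and $\espace=\mathbf{DSPACE}(2^{O(n)})$. A language is in $\ceql$ if some nondeterministic logarithmic-space, polynomial-time machine has equally many accepting and rejecting paths exactly on the members of the language. This class is closed under logarithmic-space many-one reductions.

\begin{fact}[\cite{ABO99,Mul87,Bor77}]\label{fact:rank}
Given an integer matrix and an integer $r$, deciding whether the matrix has rank less than $r$ is in $\ceql$. The rank is computable in space $O(\log^2n)$.
\end{fact}

\section{Homotopy Groups and Space-Bounded Computation}\label{sec:lower}

This section proves the lower bounds. We fix a machine model, state the key reduction, and deduce the hardness results from it. The rest of the section proves the reduction.

\subsection{Machine Model}

Let $\Gamma$ be a finite alphabet containing a blank $\blank$ and two \emph{markers} $\lm$ and $\rmk$. Let $Q$ be a finite set of states, each of which \emph{faces} either left or right. A \emph{window} is a string $aq$ or $qa$ with $a\in\Gamma$ and $q\in Q$. It is \emph{active} if the state faces the letter.

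\begin{definition}[Signed Machine]
A \emph{signed machine} $P$ consists of $\Gamma$, $Q$, an initial state $q_*$, and \emph{rules} for some of the active windows. A rule is a list of at most two windows, each with a sign. The list may be empty. We require the following.
\begin{enumerate}
\item The rule for a window without a marker lists only windows without a marker.
\item Among windows with a marker, only those of the form $\lm q$ or $q\rmk$ have rules. These rules list only windows of the form $\lm q'$ or $q'\rmk$, respectively.
\end{enumerate}
\end{definition}

A \emph{configuration of size $s$} is a string $uqv$ with $u,v\in\Gamma^*$ and $|u|+|v|=s$. It contains at most one active window. If that window has a rule, the configuration is \emph{live}, and its signed \emph{successors} are obtained by substituting the listed windows. Otherwise it is \emph{halting}. Note that a configuration with an empty rule is live but has no successors.

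The initial configuration on $j\ge0$ cells is $c_j=\lm\blank^jq_*\rmk$. We only consider machines with no infinite path of successors from any $c_j$. For a configuration $c$ with no such path, define a formal linear combination of halting configurations by
\begin{equation}\label{eq:out}
\out(c)=\begin{cases}c&\text{if $c$ is halting,}\\[2pt]
\frac13\sum_{c'}\pm\out(c')&\text{if $c$ is live,}\end{cases}
\end{equation}
where the sum runs over the signed successors of $c$. We say that $P$ \emph{cancels at $j$} if $\out(c_j)=0$.

Signed machines can simulate ordinary single-tape machines between the markers. A right move is a rule $qa\to a'q'$. A left move consists of $qa\to\bar qa'$ and $b\bar q\to q'b$, with a left-facing auxiliary state $\bar q$. Such a deterministic machine cancels exactly when its run ends with an empty rule.

\subsection{The Key Reduction}

Write $|P|=|\Gamma|+|Q|$. All polynomials in the next lemma have absolute exponents.

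\begin{lemma}\label{lem:key}
Given a signed machine $P$ and $d\in\{2,3\}$, one can construct in time polynomial in $|P|$ a $(d-1)$-connected simplicial complex $X_d$ of dimension $2d$ with the following properties for every $j\ge0$.
\begin{enumerate}
\item[(a)] $\pi_{2j+8}(X_3)$ is infinite if and only if $P$ cancels at some $j'\le j$.
\item[(b)] $\rk\pi_{j+4}(X_2)>r_j$ if and only if $P$ cancels at some $j'\le j$, where $r_j$ is an integer computable in time polynomial in $|P|$ and $j$.
\item[(c)] Given the ranks of $\pi_2(X_2),\dots,\pi_{j+4}(X_2)$, one can decide in time polynomial in $|P|$ and $j$ whether $P$ cancels at $j$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:pspace} and~\ref{thm:expspace}]
Let $M$ be a deterministic single-tape machine that decides a language $L$ using at most $j(n)\ge n$ cells. Given $x$, let $P$ write $x$ on its tape and simulate $M$. It applies an empty rule if $M$ accepts, and halts if $M$ rejects or the cells run out. Then $|P|=O(|x|)$, and $P$ cancels at some $j'\le j(|x|)$ if and only if $x\in L$.

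If $L\in\pspace$, we may take $j(n)$ to be a polynomial. Parts (a) and (b) of Lemma~\ref{lem:key} then give the two reductions with $k$ in unary. If $L\in\expspace$, take $j(n)=2^{p(n)}$ for a polynomial $p$. The complex does not depend on $j$, and $2j(|x|)+8$ has polynomially many bits, so part (a) again gives a polynomial-time reduction. The last sentence of Theorem~\ref{thm:expspace} follows from the space hierarchy theorem.
\end{proof}

\subsection{The Factored Matrix of a Machine}

We first add a phase that checks the tape. Let $Q^+$ consist of $Q$ and two new right-facing states $q_0,q_1$. Add the following rules, all with positive sign:
\[
q_0\lm\to\lm q_1,\qquad q_1\blank\to\blank q_1,\qquad q_1\rmk\to q_*\rmk .
\]
From now on, configurations may use any state of $Q^+$. The list $\cR$ of \emph{relations} consists of these formal combinations of windows:
\begin{itemize}
\item the \emph{transition relation} $3\omega-\sum\pm\omega'$ for each window $\omega$ that has a rule, where the sum runs over its signed list;
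\item the \emph{start relation} $q_0\lm$.
\end{itemize}

Let $\Phi_s$ be the following linear map. Its domain has as a basis the triples $(u,r,v)$ with $r\in\cR$, $u,v\in\Gamma^*$ and $|u|+|v|=s-1$. Its codomain has as a basis the configurations of size $s$. It sends $(u,r,v)$ to $urv$, expanded linearly. The domain of $\Phi_0$ is zero. Put $g=|\Gamma|$ and $\kappa_s=\dim\ker\Phi_s$.

\begin{lemma}\label{lem:kernel}
For every $s\ge0$,
\[
\kappa_s=\sum_{\substack{0\le j\le s-2\\ P\text{ cancels at }j}}(s-1-j)\,g^{s-2-j}.
\]
\end{lemma}

\begin{proof}
Triples with a transition relation correspond bijectively to live configurations. On their span, $\Phi_s$ is the map
\[
\Theta:c\mapsto3c-\sum_{c'}\pm c'.
\]
Let $\Theta'$ be $\Theta$ followed by the projection onto the span of the live configurations. Each configuration has at most two successors, so $\|\Theta'y\|_1\ge3\|y\|_1-2\|y\|_1=\|y\|_1$. Thus the square matrix $\Theta'$ is invertible. It follows that $\Theta$ is injective, and that the halting configurations form a basis of $\coker\Theta$. If no infinite path starts at $c$, induction using \eqref{eq:out} shows that the class of $c$ in this basis is $\out(c)$.

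Triples with the start relation are sent bijectively to the \emph{starts}, the configurations of the form $uq_0\lm v$. Since $\Theta$ is injective, $\kappa_s$ is the dimension of the space of linear dependencies among the classes of the starts in $\coker\Theta$. There are two kinds of starts.

\begin{itemize}
\item \textbf{Case 1.} The start is $uq_0\lm\blank^jv$, where $v$ is empty or begins with a letter other than $\blank$ and $\rmk$. The run halts at $u\lm\blank^jq_1v$. The class of the start is a nonzero multiple of this configuration, which determines $u$, $j$ and $v$.

\item \textbf{Case 2.} The start is $uq_0\lm\blank^j\rmk v$. After $j+2$ steps the run reaches $uc_jv$, and from then on the state stays between these two markers. The class of the start is therefore $3^{-(j+2)}\,u\out(c_j)v$. Every configuration occurring in it has the form $u\lm wqw'\rmk v$, where $q\in Q$ and $ww'$ is a marker-free word of length $j$. Such a configuration determines $u$, $j$ and $v$, by looking at the nearest marker on each side of the state.
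\end{itemize}

The state $q_1$ occurs only in the first case. So the classes of distinct starts have disjoint supports, and $\kappa_s$ is the number of starts whose class is zero. These are the starts in Case 2 for which $P$ cancels at $j$. For a given $j$, there are $(s-1-j)g^{s-2-j}$ pairs $(u,v)$ of total length $s-2-j$.
\end{proof}

\subsection{Construction of the Complex}

Begin with a wedge of $d$-spheres: one for each $q\in Q^+$, and two, named $a_L$ and $a_R$, for each $a\in\Gamma$. Associate Whitehead products with windows by
\[
aq\mapsto[a_L,q],\qquad qa\mapsto[a_R,q].
\]
Attach $2d$-cells of two kinds:
\begin{enumerate}
\item a cell along $[a_L,b_R]$ for every $a,b\in\Gamma$;
\item a cell for every $r\in\cR$, along the corresponding combination of Whitehead products.
\end{enumerate}
Call the result $X_d$. It is $(d-1)$-connected and has dimension $2d$.

\begin{lemma}\label{lem:triangulate}
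A simplicial complex of dimension $2d$ that is homotopy equivalent to $X_d$ can be constructed in time polynomial in $|P|$.
\end{lemma}

\begin{proof}
Triangulate each sphere as the boundary of a $(d+1)$-simplex, with a common base vertex. Each attaching map involves at most six spheres and has coefficients of absolute value at most $5$. Up to renaming the spheres, only finitely many such maps occur.

For each of them, simplicial approximation and the simplicial mapping cone \cite[\S2.C]{Hat02} give a fixed $2d$-dimensional complex containing the wedge of the spheres involved. Relative to this wedge, it is homotopy equivalent to the wedge with the cell attached. Glue in one copy for each of the $O(|P|^2)$ cells. Every closed simplex remains embedded, so the barycentric subdivision of the union is a simplicial complex with $O(|P|^2)$ simplices.
\end{proof}

We now compute the rational homotopy of $X_d$. Let $V_L$ and $V_R$ be spanned by the symbols $a_L$ and $a_R$, respectively, in degree $d-1$. Let $G$ be the graded vector space that contains, for each $s\ge0$,
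\begin{equation}\label{eq:G}
\coker\Phi_s\text{ in degree }(d-1)(s+1),\qquad
\ker\Phi_s\text{ in degree }(d-1)(s+1)+1 .
\end{equation}

\begin{lemma}\label{lem:homotopy}
As graded vector spaces, $\fg(X_d)\cong\Lie(V_L)\oplus\Lie(V_R)\oplus\Lie(G)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:model}, $\fg(X_d)$ is the homology of $(\Lie(A\oplus Z),\partial)$, with the following generators. The space $A=V_L\oplus V_R\oplus W$ has a generator $w_{ab}\in W$ for each cell of the first kind, and $\partial w_{ab}=[a_L,b_R]$. The space $Z=Z_0\oplus Z_1$ has the states as a basis of $Z_0$, in degree $d-1$, and the relations as a basis of $Z_1$, in degree $2d-1$. Note that $\partial Z_1\subseteq[V_L\oplus V_R,Z_0]$.

\paragraph*{The letters}
The subalgebra $\fb=\Lie(A)$ is the model of the subcomplex formed by the letter spheres and the cells of the first kind. This subcomplex is the product of the two wedges of letter spheres. Hence $H(\fb)$ has the same dimensions as $\Lie(V_L)\times\Lie(V_R)$.

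Sending $W$ to zero defines a map $\fb\to\Lie(V_L)\times\Lie(V_R)$ of differential graded Lie algebras, where the target has zero differential. It is surjective on homology, because $\Lie(V_L)$ and $\Lie(V_R)$ consist of cycles. It is therefore a quasi-isomorphism. By Fact~\ref{fact:quillen}, so is the induced map
\begin{equation}\label{eq:qi}
T(A)=U\fb\longrightarrow E:=T(V_L)\otimes T(V_R).
\end{equation}

\paragraph*{The states}
Sending $Z$ to zero is a retraction $\Lie(A\oplus Z)\to\fb$ that commutes with $\partial$. So $\fg(X_d)\cong H(\fb)\oplus H(\fk)$, where $\fk$ is its kernel. By Lemma~\ref{lem:lazard}, $\fk=\Lie(C)$ with $C=T(A)\otimes Z$. The subspace $C$ is closed under $\partial$. Indeed, $\partial(t\otimes q)=\partial t\otimes q$, and if $\partial r=\sum_i\lambda_i[x_i,p_i]$ with letter generators $x_i$ and states $p_i$, then
\[
\partial(t\otimes r)=\partial t\otimes r+(-1)^{\deg t}\sum_i\lambda_i\,tx_i\otimes p_i .
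\]
Fact~\ref{fact:quillen} now gives $H(\fk)\cong\Lie(H(C))$.

The map \eqref{eq:qi} induces a chain map $C\to E\otimes Z$. It is a quasi-isomorphism on the subcomplex $T(A)\otimes Z_0$ and on the quotient by that subcomplex. By the five lemma, it is a quasi-isomorphism. Thus $H(C)$ is the sum of the kernel and the cokernel of
\begin{equation}\label{eq:two}
E\otimes Z_1\longrightarrow E\otimes Z_0,\qquad
t\otimes r\mapsto(-1)^{\deg t}\sum_i\lambda_i\,tx_i\otimes p_i .
\end{equation}

\paragraph*{Identifying the matrix}
For words $u,v\in\Gamma^*$, let $e(u,v)\in E$ be the word $u$ in left letters, tensored with the reversal of $v$ in right letters. These elements form a basis of $E$. If $d=3$, all letters have even degree, so
\[
e(u,v)\,a_L=e(ua,v),\qquad e(u,v)\,a_R=e(u,av).
\]
Identify $e(u,v)\otimes q$ with $uqv$, and $e(u,v)\otimes r$ with $(u,r,v)$. Then \eqref{eq:two} is exactly $\bigoplus_s\Phi_s$.

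If $d=2$, the first identity acquires a sign $(-1)^m$, where $m=|v|$. Put $e'(u,v)=(-1)^{m(m-1)/2}e(u,v)$. Then
\[
e(u,v)\,a_L=(-1)^{m(m+1)/2}e'(ua,v),\qquad
e(u,v)\,a_R=(-1)^{m(m+1)/2}e'(u,av).
\]
The two signs agree. So \eqref{eq:two} is again $\bigoplus_s\Phi_s$, after changing the signs of some basis vectors.

In both cases, configurations of size $s$ have degree $(d-1)(s+1)$, and the domain of $\Phi_s$ lies one degree higher. Hence $H(C)\cong G$.
\end{proof}

\subsection{Completing the Reduction}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Use the complexes from Lemma~\ref{lem:triangulate}, and put $s=j+2$. By Lemma~\ref{lem:kernel}, $\kappa_s>0$ if and only if $P$ cancels at some $j'\le j$. Moreover, if $\kappa_s=0$, then $\kappa_i=0$ for all $i\le s$.

(a) Let $d=3$. The group $\pi_{2j+8}(X_3)\otimes\Q$ is the part of $\fg(X_3)$ in the odd degree $2s+3$. By \eqref{eq:G}, the only generators of odd degree in Lemma~\ref{lem:homotopy} are the spaces $\ker\Phi_i$, in degrees $2i+3$. If $\kappa_s>0$, there is a generator of degree $2s+3$. If $\kappa_s=0$, all generators of degree at most $2s+3$ are even, and the part in degree $2s+3$ is zero.

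(b) Let $d=2$. The number of rows of $\Phi_i$ minus its number of columns is
\[
\chi_i=(i+1)g^i|Q^+|-i\,g^{i-1}|\cR| .
\]
There are $g|Q^+|$ active windows, and $q_1\lm$ has no rule. Hence $|\cR|\le g|Q^+|$ and $\chi_i>0$. With $\kappa_{-1}=0$, \eqref{eq:G} gives
\begin{equation}\label{eq:dimG}
\dim G_{i+1}=\chi_i+\kappa_i+\kappa_{i-1}.
\end{equation}
Choose a graded subspace $G'\subseteq G$ with $\dim G'_{i+1}=\chi_i$ for all $i$, and define
\[
r_j=2\dim\Lie(V_L)_{s+1}+\dim\Lie(G')_{s+1}.
\]
This number is computable in polynomial time by Fact~\ref{fact:pbw}. The rank of $\pi_{j+4}(X_2)$ is the same expression with $G$ in place of $G'$. If $\kappa_s=0$, then $G=G'$ in degrees up to $s+1$, and the rank equals $r_j$. If $\kappa_s>0$, then $\Lie(G)$ has a generator of degree $s+1$ outside $\Lie(G')$, and the rank exceeds $r_j$.

(c) By Lemma~\ref{lem:homotopy} and Fact~\ref{fact:pbw}, the given ranks yield the dimensions of $\Lie(G)$, and then those of $G$, in degrees up to $s+1$. Equation~\eqref{eq:dimG} yields $\kappa_0,\dots,\kappa_s$ in turn. In the formula of Lemma~\ref{lem:kernel} for $\kappa_{j'+2}$, cancellation at $j'$ contributes $1$, and all other terms concern smaller tapes. So we can decide cancellation at $j'=0,1,\dots,j$ in turn. All numbers involved have polynomially many bits.
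\end{proof}

\section{Computing the Rank in Polynomial Space}\label{sec:upper}

We now prove the upper bounds, by reducing to the ranks of a few implicitly given matrices.

\begin{lemma}\label{lem:upper}
After preprocessing $X$ in polynomial time, one can define integer matrices $D_0,D_1,\dots$ with the following properties.
\begin{enumerate}
\item $D_i$ has at most $(N+1)^{i+1}$ rows and columns. It can be generated from the preprocessed input in space $O((i+1)\log N)$.
\item Given the ranks of $D_0,\dots,D_{k-1}$, one can compute $\rk\pi_k(X)$ in time polynomial in $N$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Gaussian elimination to select triangles of $X$ whose indicator cochains span a complement $\cA^2$ of $\delta C^1(X)$ in $C^2(X)$. Put $\cA^0=\Q\cdot1$, $\cA^1=0$, and $\cA^i=C^i(X)$ for $i\ge3$. Then $\cA$ is closed under $\delta$ and under products.

Its inclusion is a quasi-isomorphism. In degrees $0$ and $1$, this holds because $X$ is simply connected. In degree $2$, the cocycles in $\cA^2$ form a complement of the coboundaries within all cocycles. In higher degrees, it holds because $\delta\cA^2=\delta C^2(X)$.

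Let $D_i$ be the differential from degree $i$ to degree $i+1$ in Fact~\ref{fact:bar}. A basis in degree $i$ consists of sequences of selected triangles and higher simplices, whose dimensions minus one add up to $i$. Each sequence has length at most $i$, so there are at most $(N+1)^i$ of them. Their exact number can be found by dynamic programming. The structure constants of $\cA$ lie in $\{0,\pm1\}$ and can be read off from the simplices. An entry of $D_i$ is a signed sum of at most $2i$ of these constants. This proves the first property.

The ranks of $D_{i-1}$ and $D_i$ now give $\dim H^i(\Omega X;\Q)$ for $i\le k-1$. By Fact~\ref{fact:mm}, these are the dimensions of $U\fg(X)$. Fact~\ref{fact:pbw} converts them into the dimensions of $\fg(X)$, including $\dim\fg(X)_{k-1}=\rk\pi_k(X)$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:pspace} and~\ref{thm:expspace}]
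Run the algorithm of Fact~\ref{fact:rank} on each $D_i$ with $i<k$, regenerating entries whenever they are needed. This takes space $O(k^2\log^2N)$. Together with Lemma~\ref{lem:upper}, it computes $\rk\pi_k(X)$ in space polynomial in $N$ and $k$. That is polynomial space for unary $k$, and exponential space for binary $k$.
\end{proof}

\section{Fixing Part of the Input}\label{sec:fixed}

Both equivalences follow from Lemmas~\ref{lem:key} and~\ref{lem:upper}, applied to suitable machines.

\subsection{Fixed Degree}

Here we use signs and branching for the first time. As in \cite[Lemma 5.1]{GHIWY25}, each tape letter stores a segment of $\log n$ bits, so that a logarithmic work tape occupies a constant number of cells.

\begin{lemma}\label{lem:segments}
For every $L\in\ceql$, there is a constant $S$ with the following property. Given $x$ of length $n\ge2$, one can construct a signed machine $P$ that cancels at $j$ if and only if $j=S$ and $x\in L$. Both $|P|$ and the construction time are $O(n^c)$, where $c$ does not depend on $L$.
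\end{lemma}

\begin{proof}
Let $M$ be a machine for $L$ with a binary work tape and at most two choices per step. Put $b=\lceil\log_2n\rceil$. Choose $S$ such that $M$ uses at most $Sb$ work cells and makes fewer than $2^{Sb}$ steps.

A letter of $P$ other than a marker holds $b$ bits of the work tape and $b$ bits of a counter. The blank is the all-zero letter. A state of $P$ holds the state of $M$, its two head positions, a cell index up to $S$, and a constant number of flags. The input $x$ is built into the rules. There are $O(n^2)$ letters and $O(n\log n)$ states.

First, $P$ counts its cells deterministically and halts if their number is not $S$. In that case it does not cancel. Otherwise it performs rounds, each consisting of one full sweep to the right and one back. Every round increments the counter. If $M$ has not stopped, the round also executes one step of $M$, when the sweep reaches the segment under the work head. At that moment $P$ branches, with positive signs, if $M$ does. When the counter overflows, a last sweep erases the tape. Then $P$ enters a single halting state, with sign $+$ if $M$ accepted and sign $-$ if $M$ rejected.

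The paths of $P$ correspond to those of $M$. They all have the same length $\ell$ and end in the same configuration $c$. If $\alpha$ and $\beta$ count the accepting and rejecting paths of $M$, then $\out(c_S)=3^{-\ell}(\alpha-\beta)\,c$. This is zero exactly when $x\in L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The first statement clearly implies the second.

Assume the second, and let $L\in\ceql$. Lemma~\ref{lem:segments} and Lemma~\ref{lem:key}(a) reduce $L$ to Infiniteness with the fixed degree $k=2S+8$. The exponent of the reduction does not depend on $L$, and the exponent of the assumed algorithm does not depend on $k$. This proves the third statement.

Assume the third, and fix $k$. For each $i<k$, consider the language of pairs consisting of a preprocessed complex and a binary integer $r$ such that $\rk D_i<r$. By Lemma~\ref{lem:upper} and Fact~\ref{fact:rank}, it is in $\ceql$, and hence in $\dtime(n^C)$. The relevant pairs have length $O(N+k\log N)$, however large the matrix is. Binary search finds each rank with $O(k\log N)$ queries. Lemma~\ref{lem:upper} then gives $\rk\pi_k(X)$ in polynomial time with an exponent independent of $k$.
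\end{proof}

\subsection{Fixed Complex}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Again the first statement implies the second.

Assume the second, and let $L$ be decided by a single-tape machine $M$ within $2^{cn}$ cells, for an integer $c\ge1$. Let $j(x)$ be the integer with binary expansion $1x0^{c|x|}$, so that $2^{c|x|}\le j(x)\le2^{O(|x|+1)}$. Consider the following fixed deterministic signed machine. It counts its cells in binary on a separate track and halts unless their number has the form $j(x)$. Otherwise it simulates $M$ on $x$, and applies an empty rule exactly if $M$ accepts. It cancels at $j(x)$ if and only if $x\in L$.

Let $X_2$ be its $4$-dimensional complex. By assumption, the ranks of $\pi_k(X_2)$ for all $k\le j(x)+4$ are computable in time polynomial in $j(x)$. Lemma~\ref{lem:key}(c) then decides whether $x\in L$ in time $2^{O(|x|)}$. Thus $\espace\subseteq\mathbf{E}$, and the reverse inclusion always holds.

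Assume the third statement, and fix $X$. By Section~\ref{sec:upper}, the set of binary pairs $(k,i)$ for which the $i$-th bit of $\rk\pi_k(X)$ is $1$ lies in $\espace$, and hence in $\mathbf{E}$. The rank has $O(k)$ bits, and each relevant pair has length $O(\log k)$. So all the bits are computable in time polynomial in $k$.
\end{proof}

\subsection{Tractability in Low Dimension}

We end by recording why the dimensions in Theorem~\ref{thm:pspace} cannot be lowered for the stated connectivity. The underlying fact is classical.

\begin{proposition}\label{prop:low}
Let $d\ge2$. If $X$ is $(d-1)$-connected and has dimension at most $2d-1$, then $\rk\pi_k(X)$ is computable in time polynomial in $N$ and $k$.
\end{proposition}

\begin{proof}
The minimal Lie model of $X$ has homology $\fg(X)$ and is free on the reduced rational homology of $X$, shifted down by one. Its differential sends generators to sums of brackets \cite[\S24]{FHT01}. The generators lie in degrees $d-1$ through $2d-2$. Their differentials have degree at most $2d-3$, while every bracket has degree at least $2d-2$. So the differential vanishes, and Fact~\ref{fact:pbw} computes the dimensions of $\fg(X)$ from the Betti numbers of $X$.
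\end{proof}

\section{Conclusion and Future Work}

We have shown that the rank of $\pi_k(X)$ is complete for polynomial space, and that merely deciding whether the group is infinite is just as hard. Fixing the degree or the complex leads to questions equivalent to collapses of standard classes. In each case, the difficulty comes from a factored matrix that a small complex encodes through its Whitehead products.

Our upper bound concerns the rank and says nothing about torsion. Can the number of cyclic summands of a given prime-power order in $\pi_k(X)$ also be computed in polynomial space? A lower bound beyond $\pspace$ for this quantity would require a different source of hardness.

Two restrictions of the input also remain to be understood. We do not know the complexity of Infiniteness for simply connected complexes of dimension four or five. It would also be interesting to find the smallest dimension in which computing the rank is $\pspace$-hard for closed simply connected manifolds.

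\end{document}
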